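# Regularisation by polynomial noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that differential equations with Hölder drift can be regularised by noise that is analytic and depends on finitely many parameters. For any drift on $\mathbb R^d$ of spatial regularity $\alpha>1-\frac1{100d}$, adding almost every polynomial of degree $8d$ yields uniqueness from every initial point and a flow of $C^1$ diffeomorphisms. The order $1/d$ is sharp: for $\alpha<1-\frac1d$ there is a drift that no smooth path regularises. For fractional noise of large Hurst index $H$, we obtain well-posedness at positive times below the scaling threshold $1-1/H$.

## 1 Introduction

We study the equation
$$X_t=x+\int_s^t b(r,X_r)\,dr+w_t-w_s,\qquad t\in[0,1],\tag{1.1}$$
where $w:[0,1]\to\mathbb R^d$ is continuous and $b\in L^\infty C^\alpha$ for some $\alpha\in(0,1)$. This means that $b:[0,1]\times\mathbb R^d\to\mathbb R^d$ is Borel, bounded, and $\alpha$-Hölder in space uniformly in time. By Peano's theorem solutions exist, and a solution on a subinterval extends to $[0,1]$. They need not be unique.

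Gerencsér [Ger] showed that a noise does not have to be rough to restore uniqueness. Let $B^H$, $H\in(1,\infty)\setminus\mathbb Z$, be the $\lfloor H\rfloor$-fold integral of a fractional Brownian motion of index $H-\lfloor H\rfloor$. Then the equation with $w=B^H$ is strongly well posed if $\alpha>1-1/(2H)$. For $\alpha<1-1/H$, even uniqueness in law can fail [CdR].

Both exponents tend to $1$ as $H\to\infty$, which suggests that an infinitely smooth noise does not regularise Hölder drifts. The proofs suggest the same, since they rely on the noise being unpredictable at all small scales. A random polynomial is completely predictable from any initial segment. We show that it regularises nonetheless.

Say that $w$ *regularises* $b$ if (1.1) has exactly one solution $t\mapsto\Phi_{s,t}(x)$ for every $(s,x)\in[0,1]\times\mathbb R^d$, and every $\Phi_{s,t}$ is a $C^1$ diffeomorphism of $\mathbb R^d$. For random $w$, this is path-by-path uniqueness in the sense of Davie [Dav], for all initial conditions at once.

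A linear space $\mathcal P\subset C^{k+1}([0,1];\mathbb R^d)$ is called *$k$-nondegenerate* if, for every $t$, the map $q\mapsto(q'_t,\dots,q^{(k)}_t)$ is a bijection from $\mathcal P$ to $\mathbb R^{kd}$. The main example is the space of polynomials
$$\xi_1t+\xi_2t^2+\dots+\xi_kt^k,\qquad \xi_i\in\mathbb R^d.$$
For even $k$, trigonometric polynomials with frequencies $1,\dots,k/2$ give another.

**Theorem 1.1.** *Let $d\ge1$ and $b\in L^\infty C^\alpha$, where*
$$\alpha>1-\frac1{100d}.\tag{1.2}$$
*Let $\mathcal P$ be $8d$-nondegenerate and let $\gamma$ be any continuous path. Then $\gamma+w$ regularises $b$ for Lebesgue-almost every $w\in\mathcal P$.*

In particular, the perturbation may be an arbitrarily small polynomial. Nothing is assumed about the divergence of $b$. The dependence on the dimension in (1.2) is of the right order, whichever smooth noise is used.

**Theorem 1.2.** *Let $d\ge2$ and $0<\alpha<1-1/d$. There exists $b\in L^\infty C^\alpha$ such that, for every $w\in C^d([0,1];\mathbb R^d)$, equation (1.1) with $s=0$ has two distinct solutions for some $x$.*

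Let $\alpha_d$ be the infimum of the exponents $\alpha$ for which some random $C^\infty$ path regularises each $b\in L^\infty C^\alpha$ almost surely. The two theorems give
$$\frac1{100d}\le 1-\alpha_d\le\frac1d .$$
We do not determine the optimal constant. The point $x$ in Theorem 1.2 depends on $w$, and we leave open whether a dimension-free exponent suffices for a single prescribed initial point.

For fractional noise with $H<1$, the condition $\alpha>1-1/(2H)$ goes back to [NO, CG]. Path-by-path uniqueness and flows under this condition, for all non-integer $H$, are proved in [GaGe]. For $H\in\mathbb N+\frac12$, strong and weak well-posedness were obtained by PDE methods in [CHM] and [CM], the latter down to $1-1/H$. Galeati and Gubinelli [GaGu] showed that almost every Hölder continuous perturbation, in the sense of prevalence, has a regularising effect. These results all use infinitely many random parameters, and none of them reaches an exponent $\alpha<1$ for $C^\infty$ noise. In the opposite direction, Hess-Childs and Rowan [HR] constructed planar drifts with $\alpha<1/2$ for which uniqueness fails, from a prescribed point, under Lipschitz noise.

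Closest to our mechanism are two works in which transport across small scales creates cancellations. Champagnat and Jabin [CJ] construct an almost everywhere defined flow for Newton's equation with a bounded force in $H^{3/4}$. Colombo, Hess-Childs and Rowan [CHR] prove uniqueness, away from zeros, for *random* autonomous fields with $\alpha>1/2$. In Theorem 1.1 the drift is deterministic and arbitrary, and no initial point is discarded.

Theorem 1.1 also applies to the noise of [Ger]. With $n=\lfloor H\rfloor$, the equation driven by $B^H$ is the last line of the chain
$$dU^1=dB^{H-n},\qquad dU^i=U^{i-1}dt\quad(2\le i\le n),\qquad dX=(b(t,X)+U^n)\,dt,$$
started from $U_0=0$. Starting from $U_0=u\in\mathbb R^{nd}$ instead replaces $B^H$ by
$$B^{H,u}_t=B^H_t+\sum_{i=1}^n u_{n+1-i}\,\frac{t^i}{i!}.$$

**Corollary 1.3.** *Let $b\in L^\infty C^\alpha$ and assume (1.2).*

1. *Let $Z$ be a Gaussian process with $C^{8d+1}$ paths such that $(Z'_t,\dots,Z_t^{(8d)})$ has a density for each $t\in[0,1]$. Then $Z$ regularises $b$ almost surely.*
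2. *If $H>8d+1$, then almost surely $B^H$ regularises $b$ on $[\varepsilon,1]$ for every $\varepsilon>0$.*
3. *If $H>8d$, then for almost every $u$, the path $B^{H,u}$ regularises $b$ on $[0,1]$ almost surely.*

For $H>100d$ this includes exponents $\alpha<1-1/H$. In that range, the failure of uniqueness in [CdR] is therefore tied to the initial time, at which all derivatives of the noise vanish.

Section 2 reduces Theorem 1.1 to a bound on averages of $b$ along solutions and prepares two estimates, Lemmas 2.3 and 2.4. Section 3 proves that bound. Theorem 1.2 and Corollary 1.3 are proved in Section 4.

**Remark 1.4.** Here is a heuristic count behind the order $1/d$. The part of $b$ at spatial scale $\delta$ needs time $\tau=\delta^{1-\alpha}$ to separate two solutions at distance $\delta$. It can do so only if they stay in phase with its oscillations during that time. The $i$-th derivative of the noise moves a solution by $\tau^i$, which exceeds $\delta$ when $i<1/(1-\alpha)$. Staying in phase thus imposes about $1/(1-\alpha)$ conditions on the noise. The initial point offers only $d$ degrees of freedom with which to meet them.

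## 2 Preparations

### 2.1 Notation and basics

In Sections 2 and 3 we assume (1.2) and put
$$\beta=1-\alpha,\qquad\beta_0=\frac1{100d},\qquad\kappa=\frac{\beta_0-\beta}2>0.$$
We extend $b$ by zero to $t>1$. Constants in $\lesssim$ may depend on $d$, $\alpha$ and the norm of $b$. Lebesgue measure is denoted by $|\cdot|$.

Let $b=\sum_{j\ge0}b^j$ be the Littlewood–Paley decomposition in space, and let $b^{\le j}=\sum_{i\le j}b^i$. We always write $\delta=2^{-j}$. Then
$$\|b-b^{\le j}\|_\infty\lesssim\delta^\alpha,\qquad\|\nabla b^{\le j}\|_\infty\lesssim\delta^{-\beta}.\tag{2.1}$$
Set $f_j=\delta^{-\alpha}(b^j,\delta\nabla b^j,\delta^2\nabla^2b^j)$. For $j\ge1$ its spectrum lies in an annulus $|\xi|\asymp\delta^{-1}$. Hence, for every $n\geq0$,
$$\|\nabla^nf_j\|_\infty\lesssim_n\delta^{-n},\qquad\text{and for } j\ge1,\quad f_j=\delta^2\Delta F_j\ \text{ with }\ \|\nabla^nF_j\|_\infty\lesssim_n\delta^{-n}.\tag{2.2}$$

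Dyadic numbers are those of the form $2^{-n}$, $n\ge0$. Dyadic intervals are the intervals $[i\ell,(i+1)\ell]\subset[0,1]$ with $\ell$ dyadic and $i$ an integer. For a function $A$ of dyadic intervals, a dyadic interval $I$ and a dyadic $\ell\le|I|$, put
$$S_\ell(A;I)=\Big(\sum_{J\subset I,\ |J|=\ell}|A(J)|^2\Big)^{1/2},\qquad[A]_I=\sup_{\ell\le|I|}\ell^{-\kappa}S_\ell(A;I).$$
We apply this to a continuous path $E$ by letting $E(J)$ be its increment over $J$. Lipschitz paths have $[E]_I<\infty$. Dyadic chaining gives
$$\sup_{r,r'\in I}|E_r-E_{r'}|\le2\sum_{\ell\le|I|}S_\ell(E;I)\lesssim|I|^\kappa[E]_I.\tag{2.3}$$

For a continuous path $X$, define
$$\omega_j^X(J)=\delta^{-\beta}\sup_{|z|\le\delta}\Big|\int_Jf_j(r,X_r+z)\,dr\Big|.$$
For $|z|\le\delta$ and $n=0,1,2$, we then have
$$\Big|\int_J\nabla^nb^j(r,X_r+z)\,dr\Big|\le\delta^{1-n}\omega_j^X(J).\tag{2.4}$$
Since $f_j$ is bounded, every path satisfies
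$$S_\ell(\omega^X_j;[0,1])\lesssim\delta^{-\beta}\ell^{1/2}.\tag{2.5}$$
A solution $X$ on $[0,1]$ is called *$K$-tame* if
$$[\omega_j^X]_{[0,1]}\le K2^{-\kappa j}\qquad\text{for all }j\ge0.$$

### 2.2 Sewing along tame solutions

Deducing uniqueness from the regularity of the drift averaged along a solution is an idea from [CG, GaGu]. We need a version in which each block $b^j$ is controlled only within distance $2^{-j}$ of the solution. It rests on the following form of Young's inequality.

**Lemma 2.1.** *Let $I$ be a dyadic interval and $\mathcal D$ a subset of a Euclidean space. Let $g(r,e)$ be bounded and Borel on $I\times\mathcal D$, and continuous in $e$. Suppose that for all dyadic $J\subset I$ and all $e,e'\in\mathcal D$,*
$$\Big|\int_Jg(r,e)\,dr\Big|\le A_0(J),\qquad\Big|\int_J\big(g(r,e)-g(r,e')\big)dr\Big|\le A_1(J)|e-e'|.$$
*If $E:I\to\mathcal D$ is continuous, then $G(J)=\int_Jg(r,E_r)\,dr$ satisfies*
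$$[G]_I\lesssim[A_0]_I+|I|^\kappa[A_1]_I[E]_I.$$

*Proof.* Let $E^\ell$ be the step function that, on each dyadic interval of length $\ell$, takes the value of $E$ at the left endpoint. On an interval $J'$ of length $\ell'$, the difference $E^{\ell'}-E^{2\ell'}$ is either zero or the increment of $E$ over the sibling $\tilde J'$ of $J'$. For $|J|=\ell$, telescoping and dominated convergence give
$$|G(J)|\le A_0(J)+\sum_{\ell'<\ell}\ \sum_{J'\subset J,\ |J'|=\ell'}A_1(J')\,|E(\tilde J')|.$$
Take the $\ell^2$ norm over $J$, and bound that of the second term by its $\ell^1$ norm. By Cauchy–Schwarz,
$$S_\ell(G;I)\le S_\ell(A_0;I)+\sum_{\ell'<\ell}S_{\ell'}(A_1;I)S_{\ell'}(E;I)\lesssim\ell^\kappa[A_0]_I+\ell^{2\kappa}[A_1]_I[E]_I.\qquad\square$$

**Lemma 2.2.** *Suppose that a continuous path $w$ has the following property.*

> **(T)** *For every $R$ there is $K$ such that all solutions driven by $w$ with $|X_0|\le R$ are $K$-tame.*

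*Then $w$ regularises $b$, and the maps $\Phi_{s,t}$ are locally of class $C^{1+\kappa}$.*

*Proof.* Constants in this proof may also depend on $K$.

*First differences.* Let $X,Y$ be $K$-tame solutions. The noise cancels in $Z=Y-X$, so $Z$ is Lipschitz. Fix a dyadic interval $I$ of length $T$ and put $M=\sup_I|Z|$. Then $Z(J)=\sum_jG_j(J)$, where
$$G_j(J)=\int_J\big(b^j(r,X_r+Z_r)-b^j(r,X_r)\big)dr.$$
If $2^{-j}\ge M$, then by (2.4), Lemma 2.1 applies on the ball of radius $M$ with $A_0=M\omega_j^X$ and $A_1=\omega_j^X$. It gives
$$[G_j]_I\lesssim2^{-\kappa j}\big(M+T^\kappa[Z]_I\big).$$
If $2^{-j}<M$, then $|G_j|\le2^{-j}(\omega_j^X+\omega_j^Y)$, so $[G_j]_I\lesssim2^{-\kappa j}M$. Summing over $j$ and using (2.3), we get for any $s\in I$
$$[Z]_I\lesssim M+T^\kappa[Z]_I,\qquad M\lesssim|Z_s|+T^\kappa[Z]_I.$$
If $T$ is small enough in terms of the constants, this implies $M+[Z]_I\lesssim|Z_s|$. Passing through the $1/T$ intervals of that length, we obtain
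$$\sup_{[0,1]}|Z|+\max_{|I|=T}[Z]_I\lesssim|Z_s|\qquad\text{for every }s\in[0,1].\tag{2.6}$$

Solutions that meet a given bounded set have bounded initial values. So (T) and (2.6) give uniqueness, and show that $\Phi_{s,t}$ is locally Lipschitz with inverse $\Phi_{t,s}$.

*Second differences.* Let $X,X^+,X^-$ be $K$-tame solutions with $X^\pm_s=X_s\pm y$ and $y\ne0$. Put $Z=X^+-X$ and $W=X^++X^--2X$, so that $W_s=0$. By (2.6), there is $M\lesssim|y|$ that bounds both $\sup|X^\pm-X|$ and $[Z]_I$, for all dyadic $I$ of a sufficiently small fixed length $T$. Let $N=\sup_I|W|\le2M$. We have $W(J)=\sum_jG_j(J)$, where now $G_j(J)=\int_Jg_j(r,Z_r,W_r)\,dr$ and
$$g_j(r,z,u)=b^j(r,X_r+z)+b^j(r,X_r-z+u)-2b^j(r,X_r).$$

For $2^{-j}<3M$, tameness of the three solutions gives $[G_j]_I\lesssim2^{-(1+\kappa)j}$. These terms sum to $O(M^{1+\kappa})$.

For $2^{-j}\ge3M$, consider $\int_Jg_j(r,z,u)\,dr$ on the set $|z|\le M$, $|u|\le N$. By (2.4) it is bounded by $(2^jM^2+N)\omega_j^X(J)$. It is Lipschitz in $u$ with constant $\omega_j^X(J)$, and in $z$ with constant $4\cdot2^jM\omega_j^X(J)$. Lemma 2.1, applied in the variable $e=(2^jMz,u)$, gives
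$$[G_j]_I\lesssim2^{-\kappa j}\big(2^jM^2+N+T^\kappa[W]_I\big).$$

Summing over $j$, we find $[W]_I\lesssim M^{1+\kappa}+N+T^\kappa[W]_I$. As before, for small $T$ this yields $N\lesssim|W_{s'}|+M^{1+\kappa}$ for every $s'\in I$. Hence $\sup_{[0,1]}|W|\lesssim|y|^{1+\kappa}$.

A locally Lipschitz map whose second differences are locally $O(|y|^{1+\kappa})$ is locally $C^{1+\kappa}$; see [Ste, Chapter V, §4.3]. This applies to $\Phi_{s,t}$ and to its inverse. $\square$

### 2.3 Averaging in phase space

The next estimate is a local form of the $L^2$ velocity averaging lemma [GLPS]. It says that for most positions and velocities, free motion averages out $f_j$.

**Lemma 2.3.** *Let $j\ge1$, $t\in[0,1]$ and $\rho,U\in(0,1]$, and let $\eta:[0,\rho]\to\mathbb R^d$ be continuous. Let $Q\subset\mathbb R^d$ be a cube of side $\rho$ and $B\subset\mathbb R^d$ a ball of radius $U$. Then*
$$\int_Q\int_B\ \sup_{|z|\le2\delta}\Big|\frac1\rho\int_0^\rho f_j(t+r,\,x+z+rv+\eta_r)\,dr\Big|^2dv\,dx\lesssim\frac{\delta}{\rho U}\,|Q||B|.$$

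*Proof.* For a smooth function $h$ on the ball $|z|\le2\delta$, Sobolev's inequality bounds $\sup|h|^2$ by a constant times the average of $\sum_{|n|\le d}\delta^{2|n|}|\partial^nh|^2$. It therefore suffices to prove the estimate for fixed $z$, with $f_j$ replaced by one scalar component of $\delta^{|n|}\partial^nf_j$. Denote this component, evaluated at $(t+r,\,\cdot+z+\eta_r)$, by $g_r$. By (2.2), $g_r=\delta^2\Delta G_r$ with $|g_r|+|G_r|\lesssim1$.

Take a smooth cutoff $\chi(x,v)\ge0$ that equals $1$ on $Q\times B$ and is supported in the product of the doubled sets. Choose it to vary on scale $\rho$ in $x$ and on scale $U$ in $v$. Set
$$C(r,r')=\iint\chi(x,v)\,g_r(x+rv)\,g_{r'}(x+r'v)\,dx\,dv.$$
The operators $D_i=\partial_{v_i}-r\partial_{x_i}$ annihilate $g_r(x+rv)$, and
$$\sum_iD_i^2\big[G_{r'}(x+r'v)\big]=\delta^{-2}(r-r')^2g_{r'}(x+r'v).$$
Since $r\le\rho$ and $U\le1$, we have $|D_i^2\chi|\lesssim U^{-2}$. Two integrations by parts, together with the trivial bound, give
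$$|C(r,r')|\lesssim|Q||B|\min\Big(1,\frac{\delta^2}{U^2|r-r'|^2}\Big).$$
The average of the right side over $(r,r')\in[0,\rho]^2$ is at most $4|Q||B|\delta/(\rho U)$. $\square$

### 2.4 Well-separated times

Lemma 2.3 gains at most one power of $\delta$, whereas there are $\delta^{-d}$ initial points to consider. We will therefore use it at several times simultaneously. To find suitable times we use Wolff's two-ends reduction [Wol].

For $p\in\mathbb N$, fix a dyadic number $c_p$ with $3p^2c_p^{1/3}\le1/2$. For $I=[s,s+T]$, let $\operatorname{Sep}(I)$ be the set of $(t_1,\dots,t_p)\in I^p$ such that the points $s,t_1,\dots,t_p$ have mutual distances at least $c_pT$.

**Lemma 2.4.** *Let $\lambda$ be dyadic and let $\mathcal E\subset[0,1]$ be Borel with $|\mathcal E|\ge\lambda$. Then there is a dyadic interval $I$ of length $T\in[\lambda^{5/2},\lambda]$ such that*
$$|\operatorname{Sep}(I)\cap\mathcal E^p|\ge\tfrac12(\lambda T)^p.$$

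*Proof.* Among dyadic intervals of length at most $\lambda$, choose $I$ to maximise $|\mathcal E\cap I|\,|I|^{-1/3}$. The maximum is attained because this ratio is at most $|I|^{2/3}$.

Some interval of length $\lambda$ meets $\mathcal E$ in measure at least $\lambda^2$, so the maximum is at least $\lambda^{5/3}$. It follows that $T\ge\lambda^{5/2}$ and
$$|\mathcal E\cap I|\ge\lambda^{5/3}T^{1/3}\ge\lambda T.$$
By maximality, any interval of length $2c_pT$ meets $\mathcal E\cap I$ in measure at most $3c_p^{1/3}|\mathcal E\cap I|$. There are at most $p^2$ separation conditions. So the proportion of $(\mathcal E\cap I)^p$ outside $\operatorname{Sep}(I)$ is at most $3p^2c_p^{1/3}\le1/2$. $\square$

## 3 Proof of Theorem 1.1

We show that $\gamma+w$ has property (T) for almost every $w\in\mathcal P$. Replacing $X$ by $X-\gamma$ and $b(t,x)$ by $b(t,x+\gamma_t)$, we may assume $\gamma=0$.

Fix a Euclidean norm $|\cdot|_{\mathcal P}$ on $\mathcal P$ and an integer $R\geq1$, and let $\mathcal P_R$ be the ball of radius $R$ in $\mathcal P$. From now on, constants may also depend on $\mathcal P$ and $R$. Solutions with $w\in\mathcal P_R$ and $|X_0|\le R$ take values in a fixed ball $B_*$. Put
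$$p=4d,\qquad k=2p=8d,\qquad\lambda=2^{-\lceil\beta_0j\rceil},\qquad\rho=\delta^{1/2+\beta_0}.$$
We take $j$ larger than a constant, without further mention. Note that $\lambda\asymp\delta^{\beta_0}$ and
$$\lambda\delta^{-\beta}\le\delta^{2\kappa},\qquad\rho^{1+\alpha}\lesssim\delta\lambda,\qquad\rho^{1/2}\le\lambda.\tag{3.1}$$
The second inequality holds because $(\frac12+\beta_0)(2-\beta)\ge1+\beta_0$.

**Step 1: resonant states.** Partition $\mathbb R^d$ into cubes of side $\rho$, and let $\bar x$ be the centre of the cube containing $x$. Define
$$m_t(x,v)=\sup_{|z|\le2\delta}\Big|\frac1\rho\int_0^\rho f_j\Big(t+r,\ x+z+rv+\int_t^{t+r}b(r',\bar x)\,dr'\Big)dr\Big|,$$
and let
$$\mathcal R_t=\{(x,v):m_t(x,v)>\lambda\}.$$
These sets are jointly Borel in $(t,x,v)$ and do not depend on the noise.

On each cube $\bar x$ is constant, so Lemma 2.3 applies there. By Chebyshev's inequality, for any ball $B'$ of radius at least $\rho$ and any ball $B$ of radius $U\le1$,
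$$|\mathcal R_t\cap(B'\times B)|\lesssim\frac\delta{\lambda^2\rho U}\,|B'||B|.\tag{3.2}$$

**Step 2: resonance at $p$ separated times is unlikely.** Fix $y\in\mathbb R^d$ and a dyadic interval $I=[s,s+T]$ with $\lambda^{5/2}\le T\le\lambda$. For $w\in\mathcal P$, let $Y^w$ be the unique solution on $I$ of the mollified equation
$$Y^w_t=y+\int_s^tb^{\le j}(r,Y^w_r)\,dr+w_t-w_s.$$
We claim that, uniformly in $I$, $y$ and $(t_1,\dots,t_p)\in\operatorname{Sep}(I)$,
$$\big|\{w\in\mathcal P_R:(Y^w_{t_i},w'_{t_i})\in\mathcal R_{t_i}\text{ for all }i\}\big|\lesssim\big(\lambda\,\delta^{7/25}\big)^p.\tag{3.3}$$
The idea is to use the $p$ positions and $p$ velocities as coordinates on $\mathcal P$.

For $q\in\mathcal P$, put $\|q\|_I=\max_{1\le n\le k}T^n|q_s^{(n)}|$. Nondegeneracy and the compactness of $[0,1]$ give
$$|q|_{\mathcal P}+\|q^{(k+1)}\|_\infty\lesssim T^{-k}\|q\|_I.\tag{3.4}$$
Let $\hat q$ be the Taylor polynomial of degree $k$ of $q-q_s$ at $s$. By (3.4),
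$$\sup_I\big(|q-q_s-\hat q|+T|q'-\hat q'|\big)\lesssim T\|q\|_I.\tag{3.5}$$
Define two maps from $\mathcal P$ to $\mathbb R^{kd}$ by
$$\Lambda q=(\hat q_{t_i},\,T\hat q'_{t_i})_{i\le p},\qquad\Theta(w)=(Y^w_{t_i}-y,\,Tw'_{t_i})_{i\le p}.$$

If $\Lambda q=0$, then each component of $\hat q$ has $2p+1=k+1$ zeros counted with multiplicity, so $q=0$. Thus $\Lambda$ is a linear bijection. After rescaling $I$ to $[0,1]$, the tuples $(t_i)$ range over a fixed compact set. Hence
$$|\Lambda q|\asymp\|q\|_I\tag{3.6}$$
with uniform constants.

By (2.1) and (3.1), the Lipschitz constant of $b^{\le j}$ multiplied by $T$ is $O(\delta^{2\kappa})$. Since $\sup_I|q-q_s|\lesssim\|q\|_I$, Grönwall's lemma gives
$$\sup_I\big|Y^{w+q}-Y^w-(q-q_s)\big|\lesssim\delta^{2\kappa}\|q\|_I.$$
Together with (3.5) and (3.6), this yields, for all $w,q\in\mathcal P$,
$$|\Theta(w+q)-\Theta(w)-\Lambda q|\le\tfrac12|\Lambda q|.$$
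So $\Theta\circ\Lambda^{-1}$ distorts distances by a factor between $1/2$ and $3/2$.

Partition $\mathbb R^{kd}$ into cubes of side $T^k$, and call their preimages under $\Lambda$ *tiles*. By (3.4) and (3.6), tiles have bounded diameter in $|\cdot|_{\mathcal P}$. The tiles meeting $\mathcal P_R$ therefore have bounded total measure.

As $w$ ranges over one tile, each $Y^w_{t_i}$ stays in a ball of radius $CT^k$, and each $w'_{t_i}$ stays in a ball of radius $CT^{k-1}\le1$. Moreover,
$$T^k\ge\lambda^{20d}\asymp\delta^{1/5}\gg\rho.$$
Apply (3.2) in each of the $p$ factors, and pull back by the bi-Lipschitz map $\Theta\circ\Lambda^{-1}$. We find that the set in (3.3) occupies a fraction at most
$$C\Big(\frac{\delta}{\lambda^2\rho T^{k-1}}\Big)^p$$
of each tile. Finally, $T^{k-1}\ge\lambda^{20d-5/2}$, so
$$\frac\delta{\lambda^2\rho T^{k-1}}\lesssim\lambda\,\delta^{1/2-(20d+3/2)\beta_0}\le\lambda\,\delta^{7/25}.$$
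Summing over tiles proves (3.3).

**Step 3: the exceptional set.** With $I$, $y$ and $Y^w$ as in Step 2, put
$$\mathcal E(I,y,w)=\{t\in I:(Y^w_t,w'_t)\in\mathcal R_t\}.$$
Fix a $\delta/4$-net of $B_*$ with $O(\delta^{-d})$ points. Let $\mathcal N_j$ be the set of $w\in\mathcal P_R$ such that
$$|\operatorname{Sep}(I)\cap\mathcal E(I,y,w)^p|\ge\tfrac12(\lambda T)^p\tag{3.7}$$
for some $y$ in the net and some dyadic $I$ of length $T\in[\lambda^{5/2},\lambda]$.

For fixed $I$ and $y$, integrate (3.3) over $\operatorname{Sep}(I)$ and apply Markov's inequality. The set of $w\in\mathcal P_R$ satisfying (3.7) has measure $O(\delta^{7p/25})$. There are at most $2\lambda^{-5/2}\lesssim\delta^{-1/40}$ intervals. Since $p=4d$,
$$|\mathcal N_j|\lesssim\delta^{28d/25-d-1/40}\le\delta^{1/11}.$$
By the Borel–Cantelli lemma, almost every $w\in\mathcal P_R$ belongs to only finitely many $\mathcal N_j$.

**Step 4: arbitrary solutions.** Let $w\in\mathcal P_R\setminus\mathcal N_j$, and let $X$ be *any* solution with $|X_0|\le R$. Set
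$$n(t)=\sup_{|z|\le\delta}\Big|\frac1\rho\int_t^{t+\rho}f_j(r,X_r+z)\,dr\Big|,\qquad t\in[0,1].$$
Times $r>1$ do not contribute, since $f_j$ vanishes there. We show that
$$\int_0^1n(t)\,dt\lesssim\lambda.\tag{3.8}$$

Suppose that $|x-X_t|\le\delta$. For $0\le r\le\rho\wedge(1-t)$ we have $|X_{t+r}-\bar x|\lesssim\rho$. The Hölder continuity of $b$ and the bound on $w''$ then give
$$X_{t+r}=X_t+rw'_t+\int_t^{t+r}b(r',\bar x)\,dr'+O(\rho^{1+\alpha}).$$
By (2.2) and (3.1), the remainder changes the value of $f_j$ by $O(\lambda)$. So there is a constant $C_1$ such that
$$n(t)\le m_t(x,w'_t)+C_1\lambda\qquad\text{whenever }|x-X_t|\le\delta.\tag{3.9}$$

Let $\mathcal E=\{t:n(t)>(C_1+1)\lambda\}$, and suppose that $|\mathcal E|\ge\lambda$. Take the interval $I=[s,s+T]$ given by Lemma 2.4, and a point $y$ of the net with $|y-X_s|\le\delta/4$. By (2.1), (3.1) and Grönwall's lemma,
$$\sup_I|X-Y^w|\le\big(\delta/4+CT\delta^\alpha\big)e^{CT\delta^{-\beta}}\le\delta.$$
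Thus (3.9) gives $\mathcal E\cap I\subset\mathcal E(I,y,w)$. Lemma 2.4 now shows that (3.7) holds, which contradicts $w\notin\mathcal N_j$. Hence $|\mathcal E|<\lambda$. Since $n$ is bounded by a constant, (3.8) follows.

**Step 5: tameness.** For an interval $J$, the function
$$r\mapsto\rho^{-1}|\{t\in J:t\le r\le t+\rho\}|$$
takes values in $[0,1]$ and differs from $\mathbf 1_J$ on a set of measure at most $2\rho$. Therefore
$$\omega_j^X(J)\lesssim\delta^{-\beta}\Big(\int_Jn(t)\,dt+\rho\Big).$$
For $\ell\ge\rho$, (3.8) and (3.1) give
$$S_\ell(\omega_j^X;[0,1])\lesssim\delta^{-\beta}\big(\lambda+\rho\ell^{-1/2}\big)\lesssim\delta^{-\beta}\lambda.$$
For $\ell<\rho$, the same bound follows from (2.5) and (3.1). Combining it with (2.5), we obtain for every $\ell$
$$S_\ell(\omega_j^X;[0,1])\lesssim\delta^{-\beta}\min(\lambda,\ell^{1/2})\le\delta^{-\beta}\lambda^{1-2\kappa}\ell^\kappa\le\delta^\kappa\ell^\kappa.$$
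The last inequality uses $\beta_0(1-2\kappa)-\beta=2\kappa(1-\beta_0)\ge\kappa$.

For almost every $w\in\mathcal P_R$, this holds for all $j\ge j_0(w)$ and all solutions with $|X_0|\le R$. The finitely many $j<j_0(w)$ are covered by (2.5). So all these solutions are $K$-tame for one finite $K=K(w,R)$.

As $R$ was arbitrary, almost every $w\in\mathcal P$ has property (T). Lemma 2.2 completes the proof. $\square$

## 4 Proofs of Theorem 1.2 and Corollary 1.3

*Proof of Theorem 1.2.* We place a Peano singularity on a moving hyperplane. The initial point is then used to make the noise tangent to it to high order. Define
$$L(t,x)=x_1-\sum_{n=1}^{d-1}t^nx_{n+1},\qquad\sigma(u)=\operatorname{sgn}(u)\min(|u|^\alpha,1),\qquad b(t,x)=\sigma(L(t,x))\,e_1.$$
Then $b\in L^\infty C^\alpha$.

Let $w\in C^d$; we may assume $w_0=0$. Choose $x_1=0$, and for $1\le n\le d-1$ let $x_{n+1}$ be the $n$-th Taylor coefficient of $t\mapsto L(t,w_t)$ at $0$. Then
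$$\psi_t:=L(t,x+w_t)=L(t,x)+L(t,w_t)=O(t^d).$$
The path $X=x+w+\varphi e_1$ solves (1.1) with $s=0$ if and only if
$$\varphi_t=\int_0^t\sigma(\varphi_r+\psi_r)\,dr.\tag{4.1}$$

Put $h=1/(1-\alpha)$, so that $h<d$ and $\alpha h+1=h$. Fix $c\in(0,1)$ small enough that $(c/2)^\alpha\ge ch$. Then fix $t_0>0$ such that $|\psi_t|\le ct^h/2$ on $[0,t_0]$. On this interval,
$$\int_0^t\sigma(cr^h+\psi_r)\,dr\ge(c/2)^\alpha\,\frac{t^h}h\ge ct^h.$$
Since $\sigma$ is bounded, continuous and nondecreasing, the Picard iterates of (4.1) started from $ct^h$ increase to a solution with $\varphi_t\ge ct^h$ on $[0,t_0]$. In the same way, the iterates started from $-ct^h$ decrease to a solution with $\varphi_t\le-ct^h$. Both solutions extend to $[0,1]$. $\square$

**Remark 4.1.** The order $1/d$ is also sharp for autonomous drifts, which are the setting of [Ger]. Let $d\ge3$ and $0<\alpha<1-1/(d-1)$. With $L$ defined in dimension $d-1$, put
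$$b(x)=\sigma\big(L(x_d,(x_1,\dots,x_{d-1}))\big)e_1+Me_d.$$
If $x_d=0$ initially, the last coordinate of a solution is $\theta_t=Mt+w_t^d$. When $\theta'_0\ne0$, the function $\theta_t^n$ vanishes to order exactly $n$ at $0$. We can therefore choose $x_1,\dots,x_{d-1}$ successively so that $\psi_t=O(t^{d-1})$, and the proof above applies.

Given any random smooth path, take $M$ large and cut $b$ off outside a large ball. This gives an autonomous $C^\alpha$ drift for which uniqueness fails, from some initial point, with probability as close to $1$ as we wish.

*Proof of Corollary 1.3.* For fixed $R$ and $K$, the set of continuous paths admitting a solution with $|X_0|\le R$ that is not $K$-tame is the projection of a Borel set. It is therefore universally measurable, and so is the set of paths with property (T). Fubini's theorem thus allows us to take $\gamma$ random in Section 3, provided $w$ is independent of $\gamma$ and has a density on $\mathcal P$. By an affine change of time, the same holds on any compact interval.

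Part 3 follows from Fubini's theorem in the same way. Take for $w$ the terms of degree at most $8d$ in $B^{H,u}-B^H$, and for $\gamma$ the rest of $B^{H,u}$.

For part 1, fix $t_0$ and let $\zeta=(Z'_{t_0},\dots,Z_{t_0}^{(8d)})$. Gaussian regression gives $Z=\gamma+\Gamma\zeta$, where $\gamma$ is independent of $\zeta$ and $\Gamma:\mathbb R^{8d^2}\to C^{8d+1}$ is deterministic and linear. The first $8d$ derivatives of $\Gamma\xi$ at $t_0$ are the entries of $\xi$. By continuity, the range of $\Gamma$ is $8d$-nondegenerate on a compact interval that is a neighbourhood of $t_0$ in $[0,1]$. So $Z$ regularises $b$ there almost surely. Cover $[0,1]$ by finitely many such neighbourhoods and compose the flows.

For part 2, the paths of $B^H$ are of class $C^{8d+1}$. By the Mandelbrot–van Ness representation,
$$B^H_t=c_H\int_0^t(t-r)^{H-1/2}\,dW_r+\tilde B_t,$$
where $c_H\neq0$ and $\tilde B$ is independent of the increments of the Brownian motion $W$ on $[0,1]$. For $t>0$, the kernels $(t-r)^{H-1/2-n}$, $1\le n\le8d$, are linearly independent in $L^2(0,t)$. Hence the vector of the first $8d$ derivatives of $B^H$ at $t$ has a density. Apply part 1 on $[1/m,1]$ for each integer $m\geq2$. $\square$
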